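# Deterministic Probit Mixed Model Likelihoods in Time $\exp(d^{1/2+o(1)})$ via Optimal Transport

Claude

*Autonomous unpublished manuscript*

## Abstract

The likelihood of a probit mixed model is an integral over its $d$ random effects. Quadrature evaluates it to any accuracy, at a cost exponential in $d$. Expectation propagation is cheap, but its error cannot be prescribed. We give a deterministic algorithm that attains prescribed accuracy for every design, nested or crossed. Its running time is $\exp(d^{1/2+o(1)})$ when the sample size, the scale of the coefficients and the inverse accuracy are polynomial in $d$. The same bound holds for relative approximation of Gaussian orthant probabilities with arbitrary covariance matrix, and of the volume of any polytope with polynomially many facets. The proof has two parts. First, if no linear predictor has posterior standard deviation above $S$, then the optimal transport map from the Normal distribution to the posterior is essentially a polynomial of degree $S$. Second, any probit posterior is essentially a mixture of $\exp(d/S)$ posteriors of this kind.

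## 1 Introduction

Likelihood inference for binary response mixed models requires integration over the random effects. Hall, Johnstone, Ormerod, Wand & Yu (2018) showed that expectation propagation replaces this integration by closed-form iterations when the link is probit. They reported excellent accuracy in simulations and gave a heuristic explanation for large groups. Their work raises a basic question. Can a deterministic method evaluate the likelihood to guaranteed accuracy, whatever the design and the group sizes, without the exponential cost of quadrature?

This question contains a well-known one. Probit factors with large coefficients approximate indicators of half-spaces, so such a method also approximates the volume of a polytope. Exact evaluation of volume is #P-hard (Dyer & Frieze, 1988), whereas randomized approximation takes polynomial time (Dyer, Frieze & Kannan, 1991). A deterministic algorithm that sees a convex body only through membership queries needs exponentially many of them (Bárány & Füredi, 1987). For polytopes given by their inequalities, derandomization is a long-standing problem (e.g. Dadush, 2013).

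The general deterministic results in the literature have errors that are exponential in the dimension or codimension. Dadush & Vempala (2013) obtain a factor $(1+\varepsilon)^d$ in time $(1/\varepsilon)^{O(d)}$. Barvinok & Rudelson (2021) obtain, in polynomial time, a factor exponential in the codimension of a section of the orthant. Tandon (2026) obtains a factor $C^d$ in quasi-polynomial time by fitting polynomial maps to a Gaussian vector. Small relative error is available under structural assumptions, such as the weak dependence conditions of Barvinok (2026). We know of no published deterministic algorithm that achieves even a factor of two for general polytopes in time $2^{o(d)}$.

We achieve a factor $1+\varepsilon$ in time $\exp(d^{1/2+o(1)})$. The algorithm fits polynomial transport maps, an approach to posterior computation due to El Moselhy & Marzouk (2012) and put in convex form by Kim, Mesa, Ma & Coleman (2015). Our main task is to bound the degree that is needed. For this we use the geometry of the Monge–Ampère equation developed by Kolesnikov (2013, 2014) and Klartag & Kolesnikov (2017), following Calabi. The result is a complexity bound. It is not a practical competitor to expectation propagation, and it leaves open whether polynomial time is possible.

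Section 2 states the main theorem and Section 3 gives the algorithm. Section 4 explains the exponent $1/2$. Section 5 treats orthant probabilities and volumes. All proofs are in the supplement.

## 2 Probit Mixed Models

Consider the model
$$
y_j\mid \boldsymbol u\ \overset{\text{ind.}}{\sim}\ \text{Bernoulli}\{\Phi(\boldsymbol\beta^T\boldsymbol x_j+\boldsymbol u^T\boldsymbol z_j)\},\qquad \boldsymbol u\sim \text{Normal}(0,\Sigma),\qquad 1\le j\le n,
$$
where $\Phi$ is the standard Normal distribution function and $\boldsymbol u\in\mathbb R^d$ collects all the random effects. The vectors $\boldsymbol z_j$ are arbitrary, so random slopes, several levels of nesting and crossed factors are all included. If the data split into independent groups, each group can be treated separately. With crossed factors there is in general no such splitting.

Up to an explicit constant, the likelihood is
$$
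Z=\int_{\mathbb R^d}e^{-Q(x)}\prod_{j=1}^n\Phi\{t_j(x)\}\,dx, \tag{1}
$$
where $Q$ is quadratic and the $t_j$ are affine. Let their coefficients be rational and at most $B$ in absolute value, and let $B^{-1}I\preceq\nabla^2Q\preceq BI$. For an accuracy $\varepsilon\in(0,1)$, put
$$
N=\lceil n+d+B+1/\varepsilon\rceil .
$$

**Theorem 1.** *For every $\eta>0$ there is a deterministic algorithm that computes $\log Z$ to within $\varepsilon$. Its number of bit operations is at most $\exp(\sqrt d\,N^{\eta})$ times a polynomial in the input length.*

Thus the time is $\exp(d^{1/2+\eta})$ for every fixed $\eta>0$ when $N$ is polynomial in $d$. No assumption is made about how the responses were generated.

From now on $N$ is enlarged, if necessary, to exceed a constant depending on $\eta$, and $K=\lceil\log^2N\rceil$.

## 3 Optimal Transport Likelihood Approximation

### 3.1 Smoothed Factors and Sharpness

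Let $\psi=-\log\Phi$. For $v\ge0$ let $\psi_v(t)=E\,\psi(t+\sqrt v\,\xi)$, where $\xi$ is standard Normal.

**Definition 1.** *A potential is a function*
$$
W(x)=Q(x)+\sum_j\psi_{v_j}\{t_j(x)\}
$$
*with at most $3n$ terms in the sum. Here $Q$ is quadratic with $\nabla^2Q\succeq I/N$, the $t_j$ are affine, and all coefficients are at most $e^N$ in absolute value. The widths $\ell_j=\sqrt{1+v_j}$ are at most $N^2$.*

*Put $Z(W)=\int e^{-W}$, and let $\mu_W$ have density $e^{-W}/Z(W)$. The sharpness of term $j$ is $\operatorname{sd}(t_j)/\ell_j$, computed under $\mu_W$.*

*A pilot for $W$ is a pair $(x_0,V)$ such that, under $\mu_W$,*
$$
V/4\preceq\operatorname{Cov}(x)\preceq4V\qquad\text{and}\qquad |V^{-1/2}(Ex-x_0)|\le1 .
$$

The integral (1) is $Z(W)$ with every $v_j=0$.

### 3.2 Projection onto Polynomial Transport Maps

Let $\gamma$ be the standard Normal distribution on $\mathbb R^d$. The Brenier map $T$ is the gradient of a convex function that carries $\gamma$ to $\mu_W$. A change of variables gives
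$$
\log Z(W)=\tfrac d2\log(2\pi e)-E_\gamma\{W(T)-\log\det\nabla T\}. \tag{2}
$$
The expectation is a convex functional of the map and is minimized at $T$. We minimize it over polynomial gradient maps, after standardizing with a pilot and replacing $\gamma$ by a finitely supported distribution.

**Theorem 2.** *Fix $\eta>0$. Suppose that every term of the potential $W$ has sharpness at most $S$, where $1\le S\le N$. Given $S$ and a pilot, $\log Z(W)$ can be computed deterministically to within $N^{-20}$ in time $\exp(SN^\eta)$.*

### 3.3 Splitting of Sharp Factors

Increasing $v_j$ widens a factor and removes some mass. The lost mass can be restored by a sum of Gaussian factors.

**Theorem 3.** *Let $0<\sigma\le K^{-2}$, and let $\mathcal A$ be a set of terms of $W$, each of sharpness at least $1/(3\sigma)$. Form $W'$ by increasing $v_j$ by $\ell_j^2/K^3$ for each $j\in\mathcal A$. In time $N^{O(\sigma d+K)}$ one can list convex quadratics $q_i$ such that*
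$$
\Big|\log\sum_iZ(W'+q_i)-\log Z(W)\Big|\le N^{-20}.
$$
*Each $q_i$ is a quadratic in $(t_j)_{j\in\mathcal A}$ with coefficients of size $N^{O(1)}$.*

The exponent involves $d$, and not the number of factors.

### 3.4 Starting Values and the Full Algorithm

Pilots are found by gradually removing a Gaussian penalty, as in Gaussian cooling (Cousins & Vempala, 2018). Put $\sigma=\min(d^{-1/2},K^{-2})$. The algorithm for Theorem 1 is Solve$(W,\{1,\dots,n\})$.

---

**Algorithm 1.**

**Solve**$(W,\mathcal A)$:

1. Find the minimizer $z$ of $W$ and a bound $\nabla^2W\preceq\beta I$. Write $W_\lambda=W+\lambda|x-z|^2/2$. Start with $\lambda=10d\beta$ and $(x_0,V)=(z,I/\lambda)$.
2. Call Step$(W_\lambda-h^TV^{-1/2}(x-x_0),\mathcal A,x_0,V)$ for every $h\in\{0,\pm N^{-3}\}^d$ with at most two nonzero entries. Estimate the mean and covariance of $\mu_{W_\lambda}$ by central differences in $h$, and take these as the new $(x_0,V)$.
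3. If $\lambda=0$, return the value found for $h=0$. Otherwise multiply $\lambda$ by $1-N^{-2}$, replace it by $0$ if it is below $N^{-3}$, and go to 2.

**Step**$(W,\mathcal A,x_0,V)$:

1. If $\mathcal A$ is empty, return the value given by Theorem 2.
2. Remove from $\mathcal A$ each $j$ with $(\nabla t_j^TV\nabla t_j)^{1/2}\le\ell_j/\sigma$. For each such $j$, add to $W$ the confining terms
$$
\psi(2K+z_j)+\psi(2K-z_j),\qquad z_j(x)=\sigma\{t_j(x)-t_j(x_0)\}/\ell_j .
$$
3. Apply Theorem 3, and return $\log\sum_i\exp\{\text{Solve}(W'+q_i,\mathcal A)\}$.

---

The confining terms barely change the integral. They keep a removed term from becoming sharp again later in the recursion.

### 3.5 Approximate Best Prediction

The last pair $(x_0,V)$ computed by the outermost call approximates the best predictor $E(\boldsymbol u\mid\boldsymbol y)$ and the matrix $\operatorname{Cov}(\boldsymbol u\mid\boldsymbol y)$. Section S.4 shows that both errors are $O(N^{-2})$ in coordinates where this covariance is the identity.

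## 4 Theoretical Considerations

This section is informal and is not used in the proofs.

In standardized coordinates, a factor of sharpness $S$ is a wall of thickness $1/S$. If a transport map approaches the wall at unit speed, it must resolve features of size $1/S$. This takes Hermite polynomials of degree $S^2$.

The Brenier map slows down near every wall. At distance $u$ its speed toward the wall is at most about $\sqrt u$ (Lemma 4). Calabi's third-order identity turns this into a bound of about $\sqrt S$ on the relative rate of change of the whole Jacobian, in operator norm (Lemma 5). The bound holds however the walls meet. Higher derivatives obey the same scale (Lemma 7), so degree about $S$ suffices.

Widening all the walls to thickness $1/S$ reduces the log-integral by about $d/S$. By Theorem 3, restoring this mass takes about $\exp(d/S)$ components. The total cost is about $\exp(S+d/S)$, which is smallest at $S=\sqrt d$.

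## 5 Transferral to Orthant Probabilities and Volumes

For hard constraints the dependence on $B$ can be removed.

**Corollary 1.** *Fix $\eta>0$. Let $P\subset\mathbb R^d$ be defined by $n$ rational linear inequalities and have nonempty interior. Let $Q$ be a rational convex quadratic, and suppose that $P$ is bounded or $\nabla^2Q$ is positive definite. Then $\int_Pe^{-Q}$ can be approximated deterministically within a factor $1+\varepsilon$. The time is $\exp\{\sqrt d\,(n+d+1/\varepsilon)^\eta\}$ times a polynomial in the input length.*

Taking $Q=0$ gives volumes. Taking $P$ to be an orthant gives Multivariate Normal probabilities, with relative error and with no condition on the covariance matrix. Taking $P$ to be an order polytope (Stanley, 1986) gives the number of linear extensions of a partial order on $d$ elements. In the last two cases the time is $\exp(d^{1/2+o(1)})$, times a polynomial in the input length, for any inverse-polynomial $\varepsilon$.

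---

# Supplement

## S.1 Conventions and Two Lemmas

The letters $c$ and $C$ denote positive constants. A quantity is *negligible* if it is $O(N^{-D})$ for every $D$. An event holds *with high probability* if its complement has negligible probability.

We write $X\prec Y$ if, for each $\delta>0$, $|X|\le N^\delta Y$ with high probability. Suppose that $Y\ge N^{-C}$ is deterministic and each moment of $X$ is polynomially bounded in $N$. Then $X\prec Y$ is equivalent to $\|X\|_q\prec Y$ for every fixed $q$. All bounds are uniform over instances and indices, so union bounds over polynomially many events are allowed. For matrices, $\|\cdot\|$ is the operator norm and $\|\cdot\|_F$ is the Frobenius norm.

We use Prékopa's theorem that marginals of log-concave functions are log-concave. We also use standard facts about a log-concave variable $X$ with density $f$ and standard deviation $s$ (e.g. Lovász & Vempala, 2007):
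$$
s\sup f\le1,\qquad P(|X-EX|>rs)\le e^{1-r},\qquad P(X\le EX-cs)\ge c .
$$
In particular, the $r$th cumulant is $O_r(s^r)$ for $r\ge2$.

**Lemma 1.** *Let $\ell=\sqrt{1+v}$. The function $\psi_v$ is decreasing, $0<\psi_v''\le1$, and $\psi_v''\ge c$ on $(-\infty,0]$. Moreover:*

*(a) $|\psi_v^{(r+2)}|\le C_r(K/\ell)^r(\psi_v''+e^{-K})$ for $r\ge1$;*

*(b) $|\psi_v^{(r)}(t)|\le C_r\ell^2e^{-ct^2/\ell^2}$ for $t\ge0$ and $r\ge0$.*

**Proof of Lemma 1.** We have $\psi''(t)=1-\operatorname{Var}(\xi\mid\xi\le t)$, which lies in $(0,1)$ and tends to $1$ as $t\to-\infty$. Up to sign, the higher derivatives are cumulants of this truncated variable, so they are bounded. For $t\ge0$, differentiation gives
$$
|\psi^{(r)}(t)|\le C_r(1+t)^{r-1}e^{-t^2/2},\qquad \psi''(t)\ge c(1+t)e^{-t^2/2}.
$$
This proves the lemma for $v=0$. Convolution gives all the claims except (a) for $v>1$. In that case use
$$
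\psi_v^{(r+2)}(t)=v^{-r/2}E\{\psi''(t+\sqrt v\xi)\,\mathrm{He}_r(\xi)\},
$$
where $\mathrm{He}_r$ is the Hermite polynomial, and split the expectation at $|\xi|=K$. ∎

**Lemma 2.** *Let $W$ be a potential. Under $\mu_W$:*

*(a) for each $j$, either $\operatorname{sd}(t_j)\le C$ or $t_j\ge-K$ with high probability;*

*(b) if $W$ contains $\psi(2K+z)+\psi(2K-z)$ for an affine $z$, then $\operatorname{sd}(z)\le CK$.*

**Proof of Lemma 2.** (a) The negative log-density of $t_j$ is $\psi_{v_j}$ plus a convex function. It therefore has curvature at least $c$ on $(-\infty,0]$.

If the mode is at most $-1$, the density falls by a fixed factor within unit distance on each side. Its maximum is then at least $c$, so $\operatorname{sd}(t_j)\le C$. Otherwise the density at $-1-s$ is at most $e^{-cs^2}/\operatorname{sd}(t_j)$ for $s\ge0$, which gives the claim.

(b) The curvature is at least $c$ where $|z|\ge2K$. So the density falls by a fixed factor within distance $4K+2$ on each side of the mode, and its maximum is at least $c/K$. ∎

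## S.2 Proof of Theorem 2

We obtain time $\exp(SN^{10\eta})$ for small $\eta$, which suffices.

### S.2.1 Normalization

Change coordinates so that the pilot is $(0,I)$. Then $\nabla^2Q\preceq4I$, since $\operatorname{Cov}(x)\preceq(\nabla^2Q)^{-1}$ by the Brascamp–Lieb inequality. Also $a_j=\nabla t_j$ satisfies $|a_j|\le2S\ell_j$.

Add $\tau|x|^2/2$ to $W$, with $\tau=N^{-30}$. This changes $\log Z$ by at most $N^{-28}$. It leaves $|Ex|\le C$ and $cI\preceq\operatorname{Cov}(x)\preceq CI$. Subtract the known constant $W(0)$. Now $\tau I\preceq\nabla^2W\preceq N^CI$, and $|\nabla W(0)|\le N^C$ because $E\nabla W=0$.

Move the tangent at $x=0$ of each term into the quadratic part. We can then write
$$
W(x)=Q(x)+\sum_j\varphi_j(u_j),\qquad u_j=a_j^Tx+c_j ,
$$
where $Q$ has coefficients of size at most $N^C$. We choose the offsets $c_j$, and numbers $M_j$, as follows.

- If $|a_j|\le K\ell_j$, take $c_j=2K^2\ell_j$ and $M_j=3K^2\ell_j$.
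- Otherwise take $c_j=\min\{t_j(0)+2K\ell_j,\ 2K|a_j|\}$ and $M_j=3K|a_j|$.

With high probability $|a_j^Tx|\le K|a_j|$. Together with Lemma 2(a), this gives
$$
\ell_j\le u_j\le M_j\quad\text{with high probability}. \tag{S.1}
$$
Put $w_j=\varphi_j''+e^{-K}$. Then $\sum_jw_j(u_j)a_ja_j^T\preceq\nabla^2W$, because of the added term. For fixed $r\ge1$,
$$
|\varphi_j^{(r+2)}(u)|\prec w_j(u)\,\ell_j^{-r}\quad(u\in\mathbb R),\qquad |\varphi_j^{(r+2)}(u)|\prec w_j(u)\,u^{-r}\quad(0<u\le2M_j). \tag{S.2}
$$
Lemma 1(a) gives the first bound, and also the second when $u\le6K^2\ell_j$. Larger $u$ occur only under the second choice of $c_j$. There $t_j\ge u-2K\ell_j\ge K\ell_j$, and Lemma 1(b) applies.

Let $g\sim\gamma$, let $T$ be the Brenier map, and put $H=\nabla T$. From now on $u_j$ means $u_j(T(g))$. Caffarelli's (2000) contraction theorem, applied to $T$ and its inverse, gives
$$
\tau_1I\preceq H\preceq N^CI
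$$
for a known $\tau_1=N^{-C}$. The Monge–Ampère equation is
$$
\log\det H=W(T)-|g|^2/2+\text{constant}.
$$
By the Evans–Krylov and Schauder estimates on balls of radius $1/(1+|g|)$, $T$ is smooth and all its derivatives grow at most polynomially in $g$. We use this only to justify finiteness of moments and integration by parts.

Integration by parts under $\mu_W$ gives, for smooth vector fields $U$ with polynomially growing derivatives,
$$
E\,\nabla W(T)^TU=E\operatorname{tr}(H^{-1}\nabla U). \tag{S.3}
$$

### S.2.2 First Derivatives

We recall some facts from Sections 2 and 3 of Klartag & Kolesnikov (2017). Give $\mathbb R^d$ the Riemannian metric $H$, which is complete here, and the measure $\gamma$. The weighted Laplacian and the squared gradient are
$$
Lf=\operatorname{tr}(H^{-1}\nabla^2f)-\nabla W(T)^T\nabla f,\qquad \Gamma(f)=\nabla f^TH^{-1}\nabla f .
$$
Since $W$ is convex, the Bakry–Émery curvature is nonnegative. With $L$ acting on entries,
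$$
LT=-g,\qquad LH\succeq-I. \tag{S.4}
$$

Let $\Psi$ be the symmetric tensor $\nabla H$, written in the orthonormal frame $H^{-1/2}$. Put
$$
G_{ik}=\sum_{a,b}\Psi_{iab}\Psi_{kab},\qquad \Omega=H^{1/2}\nabla^2W(T)H^{1/2},\qquad \alpha_j=H^{1/2}a_j .
$$
The proposition in their Section 3 computes the covariant weighted Laplacian of the tensor $G$. Dropping nonnegative terms, it gives the following for a unit eigenvector $e$ of $G$ with eigenvalue $\lambda$:
$$
(LG)(e,e)\ge\tfrac12\lambda^2+\lambda\,e^T\Omega e+2\operatorname{tr}(\Psi_e\Omega\Psi_e)+2\sum_j\varphi_j'''(u_j)(\alpha_j^Te)\,\alpha_j^T\Psi_e\alpha_j . \tag{S.5}
$$
Here $\Psi_e$ is the matrix $\Psi(e,\cdot,\cdot)$.

The next proof tests (S.4) against powers of $H$, a device of Kolesnikov (2013). Letwin (2026) makes related use of the differentiated equation for moment maps.

**Lemma 3.** $\|H\|\prec1$.

**Proof of Lemma 3.** Fix an integer $p\ge2$ and put $F_p=E\operatorname{tr}H^p$. Let $\lambda_a$ be the eigenvalues of $H$, and let $h_{abc}$ be the Euclidean components of $\nabla H$ in an eigenbasis. Write $[f]_{ab}$ for the divided difference of $f$ at $\lambda_a,\lambda_b$. Multiplying $LH\succeq-I$ by $H^p$, taking the trace and integrating by parts gives
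$$
E\sum_{a,b,c}h_{abc}^2\,[\lambda^p]_{ab}/\lambda_c\le F_p. \tag{S.6}
$$

For a positive definite matrix function $A$ of $g$, we have the matrix logarithmic Sobolev inequality
$$
E\operatorname{tr}(A\log A)-\operatorname{tr}(EA\log EA)\le\tfrac12E\sum_i\operatorname{tr}(\partial_iA\,\partial_i\log A).
$$
Indeed, the expectation on the right is the rate at which the left side decreases along the Ornstein–Uhlenbeck semigroup. Its integrand is jointly convex in $(A,\partial_iA)$ by Lieb (1973), so this rate decays at least as fast as $e^{-2t}$.

For $A=H^p$, the right side is $\frac p2E\sum h_{abc}^2[\lambda^p]_{ab}[\log]_{ab}$. If $\lambda_1\ge\lambda_2\ge\lambda_3$, each ordering of this triple has weight at most $[\lambda^p]_{12}/\lambda_3$ in that sum. At least a third of the orderings have exactly this weight in (S.6). Since $h$ is symmetric,
$$
pE\operatorname{tr}(H^p\log H)-\operatorname{tr}(EH^p\log EH^p)\le\tfrac32pF_p .
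$$

The relative entropy $\operatorname{tr}A(\log A-\log A')$ is jointly convex. Applied to $(H^p,H)$, this gives
$$
\operatorname{tr}(EH^p\log EH^p)\le(p-1)E\operatorname{tr}(H^p\log H)+F_p\log\|EH\| .
$$
Adding the last two displays shows that $(\log F_p)'\le\frac32p+\log\|EH\|$. The function $p\mapsto\log F_p$ is convex and $F_0=d$. Hence $F_p\le d\,(e^{3p/2}\|EH\|)^p$.

Finally, $\|EH\|=\|E\,Tg^T\|\le\|\operatorname{Cov}(x)\|^{1/2}\le C$. Since $p$ is arbitrary, the lemma follows. ∎

The next lemma is a gradient estimate of Cheng–Yau type.

**Lemma 4.** $a_j^THa_j\prec|a_j|\max(u_j,\ell_j)$.

**Proof of Lemma 4.** Drop the index $j$, and assume $a\ne0$. We have $\Gamma(u)=a^THa$ and $Lu=-a^Tg$. With $P_s=e^{sL}$,
$$
u=P_su+\int_0^sP_r(a^Tg)\,dr. \tag{S.7}
$$
Nonnegative curvature gives the reverse Poincaré and logarithmic Sobolev inequalities (Bakry, Gentil & Ledoux, 2014, Theorems 4.7.2 and 5.5.2). These imply
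$$
\Gamma(P_sf)\le \frac{P_s(f^2)}{2s},\qquad\text{and}\qquad \Gamma(P_sf)\le\frac{(P_sf)^2\log(M/\ell)}{s}\quad\text{if }\ell\le f\le M .
$$

Let $f$ be $u$ clipped to $[\ell,M]$. By (S.1), every fixed moment of $u-f$ is negligible. Take $s=b/|a|$, where $b\in[\ell,M]$ is deterministic.

By Minkowski's inequality and invariance of $\gamma$, the integral in (S.7) has $L^q$ norm at most $C_qb$. The square root of its $\Gamma$ has $L^q$ norm at most $C_q|a|\sqrt s$. Hence $P_sf\prec|u|+b$, and
$$
\sqrt{\Gamma(u)}\prec(|u|+b)\sqrt{|a|/b}.
$$
This holds simultaneously for all $b=2^i\ell\le M$. Choose the one nearest to $u$. ∎

**Lemma 5.** *$\|G\|\prec S$, and $\|G\|\le N^C$ everywhere.*

**Proof of Lemma 5.** Put $\kappa=\max_j|\varphi_j'''(u_j)||\alpha_j|/w_j(u_j)$. By (S.1), (S.2) and Lemma 4, $\kappa^2\prec\max_j|a_j|/\ell_j\le2S$. Also $\kappa\le N^C$ everywhere.

The last term of (S.5) has absolute value at most
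$$
2\sum_jw_j|\Psi_e\alpha_j|^2+\tfrac12\kappa^2\sum_jw_j(\alpha_j^Te)^2\le2\operatorname{tr}(\Psi_e\Omega\Psi_e)+\tfrac12\kappa^2e^T\Omega e .
$$
Therefore
$$
(LG)(e,e)\ge\tfrac12\lambda^2+(\lambda-\tfrac12\kappa^2)\,e^T\Omega e .
$$
Multiply by $\lambda^{p-1}$, sum over an eigenbasis and take expectations. The left side becomes $E\operatorname{tr}(G^{p-1}LG)$, which is nonpositive by integration by parts. The last term is negative only when $\lambda<\kappa^2/2$, and $\|\Omega\|\le N^C$. So
$$
E\operatorname{tr}G^{p+1}\le N^CE\kappa^{2p},
$$
with $C$ independent of $p$. Large fixed $p$ gives the first claim, and $p\to\infty$ gives the second. ∎

Let $y\sim\gamma$ be independent of $g$, and put $g_\theta=g\cos\theta+y\sin\theta$. Write $\partial^rf$ for the $r$th derivative of $f(g_\theta)$ in $\theta$. Its distribution does not depend on $\theta$.

Given $g$, the matrix $H^{-1/2}(\partial H)H^{-1/2}$ at $\theta=0$ is a Gaussian matrix series. Its expected square is at most $\|H\|G$. Likewise $\partial u_j$ is Normal with variance at most $\|H\|a_j^THa_j$. The matrix Khintchine inequality and Lemmas 3–5 give
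$$
\upsilon:=\|H^{-1/2}(\partial H)H^{-1/2}\|+\max_j\frac{|\partial u_j|}{\max(u_j,\ell_j)}\prec\sqrt S. \tag{S.8}
$$
For all $\theta$ we also have $\upsilon\le N^C(|g|+|y|)$, even with $\ell_j$ as the denominator.

### S.2.3 Higher Derivatives

We need a matrix form of the Moser product inequality.

**Lemma 6.** *Let $f$ be a smooth matrix function on $[0,1]$ with $f(0)=0$ and $\int\|f'\|^2\le\omega^2\le1$. Let $r_1,\dots,r_s\ge1$ have sum $r$, where $s\ge2$. Let $B_0,\dots,B_s$ be matrix functions with $\|B_i\|\le2$. Then, in the $L^2$ norm built from $\|\cdot\|_F$,*
$$
\|B_0f^{(r_1)}B_1\cdots f^{(r_s)}B_s\|_2\le C_r\,\omega\,(\|f^{(r)}\|_2+\|f\|_2).
$$

**Proof of Lemma 6.** In operator norm, $f$ has Hölder-$\frac12$ norm $O(\omega)$. Extend $f$ to $\mathbb R$ by higher-order reflection and a cutoff, and let $f=\sum_{p\ge0}f_p$ be its Littlewood–Paley decomposition. Bernstein's inequalities give
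$$
\sup\|f_p^{(a)}\|\le C_r\omega\,2^{(a-1/2)p},\qquad \|f_p^{(a)}\|_2\le C_r2^{(a-r)p}(\|f^{(r)}\|_2+\|f\|_2).
$$
Expand the product. Use the second bound for a factor with the largest index $p$, and the first bound for the others. The terms with largest index $p$ contribute at most $C_r(\omega2^{-p/2})^{s-1}(\|f^{(r)}\|_2+\|f\|_2)$. Now sum over $p$. ∎

Put $\Lambda=\sqrt S\,N^\eta$.

**Lemma 7.** *For each fixed $r$,*
$$
E|\partial^rT|^2+E\|\partial^rH\|_F^2\le C_rN^C\Lambda^{2r},
$$
*where the exponent $C$ does not depend on $r$.*

**Proof of Lemma 7.** Write $f_D$ for the component of $f$ of Hermite degree $D$. Since $E\langle f(g_\theta),\tilde f(g)\rangle=\sum_D\cos^D\theta\,E\langle f_D,\tilde f_D\rangle$,
$$
E\langle\partial^rf,\partial^r\tilde f\rangle=\sum_Dp_r(D)\,E\langle f_D,\tilde f_D\rangle . \tag{S.9}
$$
Here $p_r(D)$ is the $2r$th moment of a sum of $D$ independent random signs. Thus $p_r(D)\ge D^r$ and $p_r(D+1)=\sum_{i\le r}\binom{2r}{2i}p_i(D)$. Apply (S.3) to $U=T_D$, whose gradient is $H_{D-1}$, and sum with weights $p_r(D)$. This gives
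$$
E\langle\partial^r\{\nabla W(T)\},\partial^rT\rangle=\sum_{i=0}^r\binom{2r}{2i}E\langle\partial^i(H^{-1}),\partial^iH\rangle. \tag{S.10}
$$

For $r\ge1$ put
$$
A_r=(\partial^rT)^T\nabla^2W(T)\,\partial^rT+\|H^{-1/2}(\partial^rH)H^{-1/2}\|_F^2 .
$$
By the chain rule, $\langle\partial^r\{\nabla W(T)\},\partial^rT\rangle-\langle\partial^r(H^{-1}),\partial^rH\rangle$ equals $A_r$ plus constant multiples of terms
$$
\varphi_j^{(s+1)}(u_j)\,\partial^{r_1}u_j\cdots\partial^{r_s}u_j\,\partial^ru_j
\quad\text{and}\quad
\operatorname{tr}(H^{-1}\partial^{r_1}H\cdots H^{-1}\partial^{r_s}H\,H^{-1}\partial^rH).
$$
In these terms $s\ge2$, each $r_i\ge1$ and $\sum r_i=r$. Let $R_r$ be the sum of their absolute values.

Put $h=1/\Lambda$. Call $(g,y)$ *good* if (S.1) holds at $\theta=0$ for all $j$, and $h\int_0^h\upsilon^2d\theta\le N^{-\eta}$. By (S.8) and Minkowski's inequality, this has high probability. On the good event, $H$, $u_j$ and $w_j(u_j)$ vary by factors $1+o(1)$ over $[0,h]$.

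Rescale $[0,h]$ to $[0,1]$, and apply Lemma 6, with $\omega=O(N^{-\eta/2})$, to the functions
$$
H(g)^{-1/2}H(g_\theta)H(g)^{-1/2}-I\qquad\text{and}\qquad u_j(g_\theta)/u_j(g)-1. \tag{S.11}
$$
Using (S.2), the bound $\sum w_ja_ja_j^T\preceq\nabla^2W$ and the Cauchy–Schwarz inequality, we obtain
$$
\int_0^hR_r\,d\theta\le N^{-\eta/4}\int_0^h(A_r+N^Ch^{-2r})\,d\theta .
$$

If $(g,y)$ is not good, divide $[0,h]$ into equal intervals whose length is of order $N^{-C}(1+|g|+|y|)^{-1}$. On each one, normalize the increment of $u_j$ by $\ell_j$ and use the first bound in (S.2). The same inequality results, with this shorter length in place of $h$. The extra terms have negligible expectation.

By stationarity, $ER_r\le N^{-\eta/4}EA_r+N^C\Lambda^{2r}$. It follows also that
$$
|E\langle\partial^i(H^{-1}),\partial^iH\rangle|\le C_i(EA_i+N^C\Lambda^{2i})\qquad(i\ge1).
$$
The term $i=0$ in (S.10) equals $d$. Since $EA_r$ is finite, (S.10) now gives
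$$
EA_r\le C_r\Big(\sum_{1\le i<r}EA_i+N^C\Lambda^{2r}\Big).
$$
Induction on $r$, with $\nabla^2W\succeq\tau I$ and $\|H\|\le N^C$, completes the proof. ∎

Put $\Lambda_1=\Lambda N^\eta$. Call a function $f$ of $g$ *regular* if there is a constant $C$ with $\|\partial^rf\|_q\prec N^C\Lambda_1^r$ for all fixed $r\ge0$ and $q$. Products of regular functions are regular.

Fix a smooth $\chi:\mathbb R\to[0,1]$, supported on $[-1,1]$, whose integer translates sum to one. Define $\chi_{ji}=\chi(N^\eta\log u_j-i)$, with value zero when $u_j\le0$. We keep those $i$ for which the support meets $[\ell_j,M_j]$.

**Lemma 8.** *The following are regular:*

- *the entries of $T$, of $H$, and of $(H+sI)^{-1}$ for $s\ge-\tau_1/2$;*
- *the functions $\varphi_j(u_j)$, $\varphi_j'(u_j)$ and $\chi_{ji}$.*

**Proof of Lemma 8.** For scalar functions on $[0,1]$ and $r<r'$, the Gagliardo–Nirenberg inequality states that
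$$
\sup|f^{(r)}|\le C_{r'}(\sup|f|)^{1-\alpha}(\|f^{(r')}\|_2+\|f\|_2)^\alpha,\qquad \alpha=r/(r'-\tfrac12).
$$
Apply it on the good event to the rescaled functions (S.11), testing the matrix against unit vectors. Their suprema are at most one. By Lemma 7, the last bracket is at most $N^{C+D}$ outside probability $O(N^{-D})$. Since $r'$ is arbitrary,
$$
\|H^{-1/2}(\partial^rH)H^{-1/2}\|\prec\Lambda^r,\qquad |\partial^ru_j|\prec\Lambda^ru_j .
$$
In the same way $|\partial^rT|\prec N^C\Lambda^r$.

We always have $|T|+\|H\|\le N^C(1+|g|+|y|)$. The same inequality, with $\alpha$ small, therefore shows that every fixed moment of $\partial^rT$ and $\partial^rH$ is polynomially bounded. The lemma now follows from the chain rule, (S.1), (S.2) and $H+sI\succeq H/2$. ∎

Put $k=\lceil\Lambda_1^2N^\eta\rceil$, and let $\hat f=\sum_{D\le k}f_D$. By (S.9), for regular $f$ and fixed $r$,
$$
\sum_{D>k}D^r\|f_D\|_2^2\quad\text{is negligible}. \tag{S.12}
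$$

### S.2.4 A Finite Substitute for the Normal Distribution

Matching moments to degree $2k$ integrates products of two truncations exactly. We also need to integrate nonlinear functions of truncations, at essentially the same cost.

Given finitely many expectations to preserve, Carathéodory's procedure reduces a finite distribution to at most one more atom than there are expectations (cf. Koller & Megiddo, 1994). We call this *pruning*. Take products of Gauss–Hermite rules one coordinate at a time, pruning after each. This yields a distribution $\pi$ with $N^{O(k)}$ atoms that has the moments of $\gamma$ up to degree $2k$.

Put $\lambda=\sqrt k\,N^\eta$, $m=\lceil\lambda N^\eta\rceil^2$ and $\delta=m^{-1/2}$. Start with $X_0=0$. Given the law of $X_{i-1}$, prune its product with $\pi$ to a joint law of $(X_{i-1},Y_i)$, preserving

1. all joint moments up to degree $2k$;
2. $E(1\{X_{i-1}=x\}\,Y_i^\alpha)$ for each atom $x$ and each multi-index $|\alpha|\le K$.

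Put $X_i=X_{i-1}+\delta Y_i$, and let $\nu$ be the law of $X_m$. It has the moments of $\gamma$ up to degree $2k$. The numbers of atoms satisfy $s_i\le(d+1)^Ks_{i-1}+(2d+1)^{2k}$. So $\nu$ is constructed in time $N^{O(mK+k)}$.

Write $F\approx F'$ if, for every $D$, $|F-F'|\le N^{-D}$ with high probability under $\nu$. The next proof is a replacement argument with a smooth cutoff, in the style of Kane (2011).

**Lemma 9.** *If $f_1$ and $f_2$ are regular, then $\widehat{f_1f_2}\approx\hat f_1\hat f_2$.*

**Proof of Lemma 9.** Put $\rho=\widehat{f_1f_2}-\hat f_1\hat f_2$.

*Rotation derivatives.* Introduce independent standard Normal vectors $y_1,y_2,\dots$ and the operators $\mathcal D_i=y_i^T\nabla_g-g^T\nabla_{y_i}$. For a word $w$, let $\mathcal D_w$ be the corresponding product. If $f$ depends only on $g$, then $\mathcal D_wf$ is a polynomial of degree at most $|w|$ in the $y_i$. Write $[\,\cdot\,]$ for the $L^2$ norm over the $y_i$. For polynomials of bounded degree, all Gaussian $L^q$ norms are comparable.

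Each $\mathcal D_i$ is the difference of an operator that moves one unit of Hermite degree from $g$ to $y_i$ and its adjoint. On bidegree $(a,b)$, the first operator has norm at most $\sqrt{a(b+1)}$. Hence
$$
\|\mathcal D_wf\|_2^2\le C_w\sum_D(1+D)^{|w|}\|f_D\|_2^2. \tag{S.13}
$$
By (S.12), (S.13) and the Leibniz rule, $E_\gamma[\mathcal D_w\rho]$ is negligible for each fixed $w$.

For any truncation $\hat f$, the function $[\mathcal D_w\hat f]^2$ is a polynomial of degree at most $2k$. So under every law with Gaussian moments up to degree $2k$,
$$
E[\mathcal D_w\rho]\le C_wN^Ck^{|w|/2}=C_wN^{C-\eta|w|}\lambda^{|w|}. \tag{S.14}
$$

*The test function.* Fix $D$, and take an integer $R\ge(C+2D)/\eta$. Define
$$
\Xi(g)=1+N^{2D}\sum_{|w|\le R}\lambda^{-2|w|}[\mathcal D_w\rho]^2,
$$
where the words use the letters $1,\dots,R$ and include the empty word. Let $\vartheta:\mathbb R\to[0,1]$ be smooth, equal to $0$ below $2$ and to $1$ above $3$. Then $E_\gamma\vartheta(\Xi)$ is negligible.

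We show that replacing one Gaussian increment by $Y_i$ changes $E\vartheta(\Xi)$ by $O(N^{-D})$. Summing over the $m$ increments will give $\nu(\Xi\ge3)=O(mN^{-D})$. Since $\Xi<3$ implies $|\rho|\le2N^{-D}$, and $D$ is arbitrary, this proves the lemma.

*One replacement.* Let $\sin\theta_0=\delta$, and put
$$
g=\big(X_{i-1}+\sqrt{1-i\delta^2}\,g'\big)/\cos\theta_0 ,
$$
where $g'\sim\gamma$ is independent. The two points to compare are $g\cos\theta_0+Y\sin\theta_0$, with $Y=Y_i$ or with $Y$ an independent Gaussian. In both cases $(g,Y)$ has Gaussian moments up to degree $2k$, and $Y$ given $g$ has Gaussian moments up to degree $K$.

Let $\mathcal D_0$ generate the rotation of $(g,Y)$. Expand $\Xi(g\cos\theta+Y\sin\theta)$ in $\theta$, with a remainder of fixed order $r$.

By the Leibniz rule, the remainder involves products of at most four factors $[\mathcal D_0^a\mathcal D_w\hat f]$, evaluated along the rotation. Rotation preserves the moment matching. By (S.13), the Sobolev inequality in $\theta$ and Markov's inequality, each factor is at most $N^{C+D}k^{(a+|w|)/2}$ throughout $[0,\theta_0]$, outside probability $O(N^{-D})$. The remainder is then $O\{N^{4C+6D}(\theta_0\sqrt k)^r\}$. Choose $r$ so that this is $O(N^{-D})$.

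The coefficient $\mathcal D_0^a\Xi$ is a polynomial of degree at most $a$ in $Y$. After relabelling letters, its Gaussian $L^1$ norm in $Y$ is bounded in terms of $[\mathcal D_w\rho]$ with $|w|\le R+r$. Words of length at most $R$ are controlled by $\Xi(g)$. By (S.14), the longer ones satisfy $[\mathcal D_w\rho]\le N^{-D}\lambda^{|w|}$, outside a set of $g$ of probability $O(N^{-D})$. So this norm is at most $C\lambda^a\Xi(g)$.

Since $\lambda\theta_0=O(N^{-\eta})$, we have shown that, outside probability $O(N^{-D})$,
$$
\Xi(g\cos\theta_0+Y\sin\theta_0)=\Xi(g)\{1+e_g(Y)\}+O(N^{-D}).
$$
Here $e_g$ is a polynomial of degree less than $r$, with Gaussian $L^q$ norms $O_q(N^{-\eta})$. We set $e_g=0$ for the exceptional $g$.

On $|z|\le\frac12$, the function $z\mapsto\vartheta\{\Xi(g)(1+z)\}$ has derivatives bounded uniformly in $g$, because it is constant there when $\Xi(g)\ge6$. It therefore differs from its Taylor polynomial of degree $q-1$ by at most $C_q|z|^q$, for all real $z$. Take $q$ even with $\eta q\ge D$. For large $N$ we have $qr\le K$. The conditional expectations under the two choices of $Y$ then differ by $O(N^{-D})$, as required. ∎

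**Lemma 10.** *Let $f$ be regular.*

*(a) If $|f|\le b$ for a constant $b\ge N^{-C}$, then $\hat f\prec b$ under $\nu$.*

*(b) The integral $\int\hat f^2d\nu$ over a set of negligible $\nu$-probability is negligible.*

*(c) With high $\nu$-probability $\hat H\succeq\tau_1I/2$. Also $\widehat{(H+sI)^{-1}}\approx(\hat H+sI)^{-1}$ for $0\le s\le N^{O(1)}$.*

*(d) $\widehat{\varphi_j(u_j)}\approx\varphi_j(\hat u_j)$ and $\widehat{\varphi_j'(u_j)}\approx\varphi_j'(\hat u_j)$.*

**Proof of Lemma 10.** By Lemma 9, truncation commutes up to $\approx$ with any fixed number of multiplications.

(a) We have $\hat f^{\,p}\approx\widehat{f^p}$, whose $L^2(\nu)$ norm is at most $b^p$. Apply Markov's inequality with $p$ large.

(b) By moment matching and (S.12), $E_\nu(\hat f^2-\widehat{f^2})$ is negligible. Enlarge the given set to include the points where $|\hat f^2-\widehat{f^2}|>N^{-D}$. The two functions then have the same integral over the enlarged set, up to $O(N^{-D})$. The integral of $\widehat{f^2}$ over it is negligible by the Cauchy–Schwarz inequality.

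(c) Put $R_s=(H+sI)^{-1}$. We have $(\hat H+sI)\hat R_s\approx I$. By (a), $\|\hat R_s\|$ and $\|\hat H\|$ are at most $N^C$ with high probability. So $\hat H$ has no eigenvalue within $N^{-C}/2$ of $-s$. Let $s$ run over a sufficiently fine grid of polynomial size in $[-\tau_1/2,N^C]$. This gives the first claim, and the second follows.

(d) By (S.1), $\sum_i\hat\chi_{ji}\approx1$. So with high probability some $|\hat\chi_{ji}|$ is at least $1/N$.

Put $b=\exp(iN^{-\eta})$. The function $\chi_{ji}\cdot(u_j/b-1)^p$ is bounded by $C_pN^{-\eta p}$. By (a), $\hat\chi_{ji}\cdot(\hat u_j/b-1)^p\prec N^{-\eta p}$. Since $p$ is arbitrary, $\hat u_j/b-1\prec N^{-\eta}$ for the index $i$ just found.

Let $P$ be the Taylor polynomial of $\varphi_j$ at $b$, of degree $p-1$. By (S.2), $\chi_{ji}\cdot\{\varphi_j(u_j)-P(u_j)\}$ is bounded by $N^{C-\eta p}$, with $C$ independent of $p$. Hence (a) gives $\widehat{\varphi_j(u_j)}-P(\hat u_j)\prec N^{C+1-\eta p}$. By (S.2) again, $\varphi_j(\hat u_j)-P(\hat u_j)\prec N^{C-\eta p}$. Now take $p$ large. The proof for $\varphi_j'$ is the same. ∎

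### S.2.5 Completion of the Proof

Let $\log_*$ equal $\log$ on $[\tau_1/2,\infty)$ and follow its tangent line to the left. For polynomial gradient fields $U$ of degree at most $k$, define
$$
J(U)=E_\nu\{W(U)-\operatorname{tr}\log_*\nabla U\}.
$$
This function is $\tau$-strongly convex in the $L^2(\gamma)$ norm. The algorithm returns $\frac d2\log(2\pi e)-\min J$, plus the known constants from the normalization.

The field $\hat T$ is a gradient, and $\nabla\hat T-\hat H$ has negligible $L^2$ norm. By Lemma 10(c,d),
$$
W(\hat T)\approx\widehat{W(T)},\qquad \nabla W(\hat T)\approx\widehat{\nabla W(T)},\qquad \log_*'(\nabla\hat T)\approx\widehat{H^{-1}} .
$$
The function $W$ grows at most quadratically, $\nabla W$ and $\log_*$ grow at most linearly, and $\log_*'$ is bounded, all with constants $N^C$. By Lemma 10(b), the first difference is therefore negligible in $L^1(\nu)$, and the other two are negligible in $L^2(\nu)$.

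For any $D$, a Riemann sum with polynomially many terms approximates
$$
\log x=\int_0^\infty\{(1+s)^{-1}-(x+s)^{-1}\}\,ds
$$
to within $N^{-D}$ on $[\tau_1/2,N^C]$. So Lemma 10(b,c) shows that $E_\nu\operatorname{tr}\log_*\nabla\hat T-E_\gamma\log\det H$ is negligible. Thus $J(\hat T)$ differs negligibly from the expectation in (2).

Up to a negligible multiple of $\|U\|_2$, the derivative of $J$ at $\hat T$ in direction $U$ is
$$
E_\nu\big\{\widehat{\nabla W(T)}^{\,T}U-\operatorname{tr}(\widehat{H^{-1}}\,\nabla U)\big\}.
$$
This is zero by moment matching and (S.3). By strong convexity, $J(\hat T)-\min J$ is negligible, and the minimizer has norm at most $N^C$.

The problem has $N^{O(k)}$ variables and $N^{O(mK+k)}$ summands, and $m=O(SN^{9\eta})$. The ellipsoid method solves it to accuracy $N^{-21}$ in time $\exp(SN^{10\eta})$.

It remains to note the arithmetic precision. The numbers of atoms, and the values of the polynomials used above, are at most $\exp(N^{O(1)})$. So it suffices to carry $N^{O(1)}$ bits, rounding the weights after each pruning. The resulting moment errors contribute negligibly to every estimate. ∎

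## S.3 Proof of Theorem 3

Expectations in this section are under $\mu_W$. Write $\psi_j$ for $\psi_{v_j}$, and put
$$
\rho_j=\psi_{v_j+\ell_j^2/K^3}-\psi_j,\qquad \rho(x)=\sum_{j\in\mathcal A}\rho_j\{t_j(x)\}.
$$
By Jensen's inequality $\rho_j\ge0$, and $e^{-W}=e^{-W'}e^\rho$. We first prove that
$$
Ee^\rho\le e^{C\sigma d+1}. \tag{S.15}
$$

Integration by parts gives $E\,\nabla W^T(x-Ex)=d$. By convexity, $Q$ and each term of $W$ make nonnegative contributions. Hence
$$
\sum_{j\in\mathcal A}E\{|\psi_j'(t_j)|\,(Et_j-t_j)\}\le d .
$$
For $j\in\mathcal A$, Lemma 2(a) gives $t_j\ge-K$ with high probability. So
$$
Et_j\ge c\operatorname{sd}(t_j)-K\ge c'\ell_j/\sigma\ge2K\ell_j .
$$
Where $t_j\le K\ell_j$, we have $Et_j-t_j\ge c'\ell_j/(2\sigma)$. Where $t_j>K\ell_j$, Lemma 1(b) makes $t_j|\psi_j'(t_j)|$ negligible. Therefore
$$
\sum_{j\in\mathcal A}\ell_jE|\psi_j'(t_j)|\le C\sigma d+o(1).
$$

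Replace each $t_j$, $j\in\mathcal A$, by $t_j+s\ell_j$. By Prékopa's theorem the integral of $e^{-W}$ is log-concave in $s$. Comparing its logarithm at $s=1$ with the tangent at $s=0$ gives
$$
E\exp\sum_{j\in\mathcal A}\{\psi_j(t_j)-\psi_j(t_j+\ell_j)\}\le e^{C\sigma d+o(1)}. \tag{S.16}
$$

Put $w=\psi_j''+e^{-K}$. By Lemma 1(a), $\log w$ has Lipschitz constant at most $CK/\ell_j$. Taylor's formula then gives $\rho_j(t)\le C\ell_j^2K^{-3}w(t)$. Since $\psi_j$ is decreasing,
$$
\psi_j(t)-\psi_j(t+\ell_j)\ge\int_0^{\ell_j}s\,\psi_j''(t+s)\,ds\ge c\,\ell_j^2K^{-2}w(t)-\ell_j^2e^{-K}.
$$
For large $N$, the left side is at least $\rho_j(t)$ minus a negligible amount. So (S.16) implies (S.15).

Each $\rho_j$ is bounded by $N^C$, has Lipschitz constant at most $N^C$, and is negligible beyond $2K\ell_j$. Restrict it to $[-K-1,2K\ell_j+1]$, convolve with a Normal density of width $N^{-C'}$, and take a fine Riemann sum. This yields a positive combination $\tilde\rho_j$ of $N^{O(1)}$ Normal densities with
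$$
\tilde\rho_j\le\rho_j+N^{-25}\ \text{ on }\mathbb R,\qquad \tilde\rho_j\ge\rho_j-N^{-25}\ \text{ on }[-K,\infty).
$$
Weights below a suitable inverse power of $N$ may be discarded.

Put $\tilde\rho=\sum_{j\in\mathcal A}\tilde\rho_j(t_j)$ and $M=\lceil C'(\sigma d+K)\rceil$. Expanding the powers gives
$$
\sum_{r=0}^M\tilde\rho^{\,r}/r!=\sum_ie^{-q_i},
$$
with $N^{O(M)}$ convex quadratics $q_i$ of the stated form. Then
$$
\sum_iZ(W'+q_i)\big/Z(W)=E\big[e^{\tilde\rho-\rho}\,P\{\text{Poisson}(\tilde\rho)\le M\mid x\}\big].
$$
We always have $\tilde\rho-\rho\le N^{-23}$. With high probability every $t_j\ge-K$ for $j\in\mathcal A$, and then $\tilde\rho-\rho\ge-N^{-23}$. Finally,
$$
P\{\text{Poisson}(\tilde\rho)>M\}\le2^{-M}Ee^{\tilde\rho},
$$
which is negligible by (S.15) when $C'$ is large. ∎

## S.4 Proof of Theorem 1

**Depth.** Only convex quadratics are ever added to $Q$. So each original term satisfies $\operatorname{sd}(t_j)\le|\nabla t_j|\sqrt B\le N^2$ throughout. Given valid pilots, a term that stays in $\mathcal A$ has $\ell_j\le2\sigma N^2$, and $\ell_j^2$ is then multiplied by $1+K^{-3}$. Hence the recursion has depth at most $K^4$, and all widths are at most $N^2$.

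We argue by induction on the number of widenings that remain possible. The claim is that each level adds at most $2N^{-20}$ to the error. In particular, every returned value is within $N^{-10}$ of its target.

**Correctness of Step.** Suppose that Step receives a pilot. If $\mathcal A$ is empty, every original term has been confined. By Lemma 2(b), all terms, including the confining ones, have sharpness at most $S=CK/\sigma$. So Theorem 2 applies.

Otherwise, each new $z_j$ has mean at most $1$ in absolute value and standard deviation at most $2$. Thus $|z_j|\le K$ with high probability. The confining factors are at most one, and with high probability are negligibly different from one. They change the integral and the standardized moments negligibly.

The terms left in $\mathcal A$ therefore have sharpness at least $1/(3\sigma)$, and Theorem 3 applies. All summands are positive, so relative errors in the recursive calls are not amplified.

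**Correctness of Solve.** For the initial $\lambda$, the covariance of $\mu_{W_\lambda}$ lies between $I/(\lambda+\beta)$ and $I/\lambda$. Also
$$
\lambda|Ex-z|=|E\nabla W|\le\beta\sqrt{d/\lambda}.
$$
So the initial pair has standardized errors at most $1/10$.

Given a pilot, the standardized cumulant generating function has bounded third derivatives near the origin. Its central differences give each entry of the mean and covariance with error $O(N^{-3}+N^{-10}N^6)$. The new pair therefore has standardized errors $O(N^{-2})$, in Euclidean and operator norm respectively. This also proves the claim in Section 3.5.

We check that this pair is a pilot at the next stage. Since $W$ increases along rays from $z$, dilation about $z$ gives $Z(W_{\lambda/2})\le2^{d/2}Z(W_\lambda)$. That is, $E\exp(\lambda|x-z|^2/4)\le2^{d/2}$ under $\mu_{W_\lambda}$. By Jensen's inequality, multiplying $\lambda$ by $1-N^{-2}$ produces a distribution at $\chi^2$ divergence $O(d/N^2)$. The same bound holds for the final step to $\lambda=0$, because $\nabla^2W\succeq I/N$.

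The small linear tilts also have $\chi^2$ divergence $o(1)$. By the Cauchy–Schwarz inequality and the fourth moment bound for log-concave variables, all standardized means and variances change by $o(1)$. So every call to Step receives a pilot.

**Cost.** The Hessian bound and the coefficient sizes grow by factors $N^{O(1)}$ per level. They are therefore at most $N^{O(K^4)}$. So each call to Solve makes $N^{O(1)}$ calls to Step, and $N^{O(1)}$ bits of precision suffice throughout.

Each call to Step makes $N^{O(\sigma d+K)}$ calls to Solve. The total time is at most
$$
N^{O\{K^4(\sigma d+K)\}}\exp\{(CK/\sigma)N^\eta\},
$$
apart from the cost of reading and rounding the input. Since $\sigma d\le\sqrt d$ and $1/\sigma\le\sqrt d+K^2$, this is at most $\exp(\sqrt d\,N^{2\eta})$ for large $N$. Replacing $\eta$ by $\eta/2$ completes the proof. ∎

## S.5 Proof of Corollary 1

Put $N_1=n+d+1/\varepsilon$. By convex quadratic programming, normalize so that $\min_PQ=0$. The set $\{x\in P:Q(x)\le1\}$ is a convex body. In polynomial time, the ellipsoid method finds affine coordinates in which it contains the unit ball and lies in the ball of radius $2d^2$ (Grötschel, Lovász & Schrijver, 1988, Section 4.6).

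In these coordinates $Q$ has bounded coefficients, since $0\le Q\le1$ on the unit ball. The constraints may be written $a_j^Tx\le b_j$, with $|a_j|=1$ and $b_j\ge1$. Convexity gives $Q(x)\ge|x|/(4d^2)-1$ on $P$, while the integral is at least $\exp\{-O(d\log 2d)\}$. So all but a negligible fraction of the integral comes from $|x|\le N_1^C$.

We may therefore cap each $b_j$ at $N_1^C$ and add $N_1^{-C'}|x|^2$ to $Q$, with relative error at most $\varepsilon/10$. Let $Z_P$ be the resulting integral. We still have $Q\ge0$ on $P$ and $Q(0)\le1$. Convexity along rays gives
$$
\int_{sP}e^{-Q}\le s^de^{s-1}Z_P\quad(s\ge1),\qquad \int_{sP}e^{-Q}\ge s^de^{s-1}Z_P\quad(0<s\le1).
$$

Put $F(x)=\prod_j\Phi\{N_1^8(b_j-a_j^Tx)\}$. On $(1-N_1^{-4})P$, this differs negligibly from one. Everywhere, it is at most the probability that $x\in(1+N_1^{-8}|\xi|)P$. The last display therefore shows that
$$
\int Fe^{-Q}=\{1+O(N_1^{-3})\}Z_P .
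$$
After rounding its coefficients, this integral has the form (1) with $B=N_1^{O(1)}$. Theorem 1, applied with a smaller $\eta$, completes the proof. ∎
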